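\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\e}{\varepsilon}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Uniform limits and the dominant energy condition]{Initial data sets with the dominant energy condition: Uniform limits and backreaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
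We use Ricci flow smoothing to study the dominant energy condition under weak convergence of initial data sets. We prove that, in every dimension, the condition passes to a smooth limit when the metrics converge uniformly, the second fundamental forms converge as distributions, and the mean curvatures stay bounded. No bound is imposed on derivatives of the metrics or on the trace-free second fundamental forms. This extends Gromov's $C^0$-limit theorem for scalar curvature to initial data sets. Conversely, in dimension at least three, every initial data set satisfying the condition is locally such a limit of vacuum data. Thus the dominant energy condition describes exactly the backreaction that the vacuum constraint equations can produce in this topology. The proof tests the constraints against a solution of a backward heat system along the Ricci flow.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

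Curvature involves two derivatives of the metric, yet some curvature inequalities survive limits in which all control on derivatives is lost. Gromov \cite{Gromov} discovered that this is so for lower bounds on scalar curvature: they pass to smooth $C^0$-limits of Riemannian metrics. Bamler \cite{Bamler} gave a second proof by Ricci flow. The statement is one-sided, since Lohkamp \cite{Lohkamp} showed that scalar curvature can be lowered by $C^0$-small deformations. In general relativity, non-negative scalar curvature is the time-symmetric case of the dominant energy condition, which is the hypothesis of the spacetime positive mass theorem \cite{SchoenYau,Witten}.

Gromov's theorem has since been developed in several directions. Burkhardt-Guim \cite{BG} built on it a theory of scalar curvature for continuous metrics. Richard \cite{Richard} and Lebedeva--Petrunin \cite{LP} obtained limit theorems for other curvature conditions. Quantitative versions and weaker modes of convergence were recently treated by Mazurowski--Yao \cite{MY1,MY2} and Lee \cite{Lee}. These results concern a Riemannian metric alone. The aim of this paper is to prove the limit theorem for initial data sets.

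\begin{defn}\label{defn:DEC}
An \emph{initial data set} on a manifold $M^n$ is a pair $(g,k)$ consisting of a Riemannian metric and a symmetric $2$-tensor. Its \emph{mean curvature} is $H=\tr_gk$, and its \emph{energy and momentum densities} are
\[
\mu=\tfrac12\left(R+H^2-|k|^2\right),\qquad J=\dv k-dH,
\]
where $R$ is the scalar curvature of $g$. The pair is \emph{vacuum} if $\mu=0$ and $J=0$. It satisfies the \emph{dominant energy condition} if $\mu\geq|J|_g$.
\end{defn}

The new difficulty lies in $J$. It contains the product of $k$ with the Christoffel symbols of $g$, and uniform convergence of metrics says nothing about this product.

In relativity the same question is known as the problem of backreaction. Burnett \cite{Burnett} considered vacuum spacetimes that converge uniformly with bounded first derivatives, and conjectured that the limits are the solutions of the Einstein--massless Vlasov system. Under bounds of the same type, Green--Wald \cite{GW} proved that the effective stress-energy tensor is trace-free and satisfies the weak energy condition. Huneau--Luk \cite{HL1} proved that the limit solves the Vlasov system in generalized wave coordinates, again under derivative bounds. Luk--Rodnianski \cite{LR} allowed concentration, assuming additional angular regularity; see \cite{HL2} for a survey. Each of these works controls first derivatives of the metrics. To our knowledge, without such control it was not known whether the dominant energy condition passes to the limit, even when the second fundamental forms converge uniformly.

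Our main result is the following. Subscripts on $H$, $\mu$, $J$ refer to the corresponding initial data set.

\begin{thm}\label{thm:main}
Let $(g_i,k_i)$, $i\in\mathbb N\cup\{\infty\}$, be smooth initial data sets on $M^n$, $n\geq2$, such that
\begin{enumerate}
\item[(i)] $g_i\to g_\infty$ in $C^0_{\loc}$,
\item[(ii)] $k_i\to k_\infty$ in the sense of distributions,
\item[(iii)] the mean curvatures $H_i$ are locally uniformly bounded.
\end{enumerate}
Let $\mu_0$ be a continuous function and $J_0$ a continuous $1$-form. If
\begin{equation}\label{eqn:hyp}
\mu_i-\mu_0\geq|J_i-J_0|_{g_i}
\end{equation}
for all $i\in\mathbb N$, then \eqref{eqn:hyp} also holds for $i=\infty$. In particular, the dominant energy condition passes to the limit.
\end{thm}

\begin{rem}
The case $k_i=0$, $J_0=0$ is Gromov's theorem. The hypotheses hold if $(g_i,k_i)$ converges uniformly. They also allow $k_i$ to oscillate and to concentrate, and $H_i$ need not converge strongly. If $(\mu_i,J_i)\to(\mu_0,J_0)$ locally uniformly, we may apply the theorem with $\mu_0$ slightly decreased. It follows that the defect $(\mu_\infty-\mu_0,J_\infty-J_0)$ satisfies the dominant energy condition, whatever the matter model.
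\end{rem}

The conclusion cannot be improved, even for vacuum data. This settles the local backreaction problem for the constraint equations in the above topology.

\begin{thm}\label{thm:vacuum}
Let $(g_\infty,k_\infty)$ be a smooth initial data set on $M^n$, $n\geq3$. It satisfies the dominant energy condition if and only if every point has a neighborhood carrying smooth vacuum initial data sets $(g_i,k_i)$ for which {\rm(i)--(iii)} hold.
\end{thm}

The new implication in Theorem~\ref{thm:vacuum} is the necessity of the energy condition. The construction of the vacuum data is a simple local version of known high-frequency constructions \cite{CB,Touati}.

For spacetimes in the maximal gauge with zero shift, uniform convergence of the Lorentzian metrics is enough on its own.

\begin{thm}\label{thm:maximal}
Let $\mathbf g_i=-\alpha_i^2d\tau^2+g_i(\tau)$, $i\in\mathbb N\cup\{\infty\}$, be smooth Lorentzian metrics on $I\times M$, where $I$ is an open interval, and suppose that $\mathbf g_i\to\mathbf g_\infty$ in $C^0_{\loc}$. If for each $i\in\mathbb N$ the slices $\{\tau\}\times M$ are maximal and satisfy the dominant energy condition, then the slices of $\mathbf g_\infty$ satisfy the dominant energy condition.
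\end{thm}

\begin{rem}
These results concern the constraints only. They do not address the transport equation in Burnett's conjecture. We do not know whether (iii) can be omitted. That only the trace of $k$ should matter is suggested by Witten's argument \cite{Witten}, in which the Dirac operator depends on $k$ only through $H$. Our proof does not use spinors.
\end{rem}

The method comes from the work of Lee--Litzinger--Simon \cite{LLS} on distributional scalar curvature, which builds on \cite{JSZ,LS}. They test the scalar curvature of a Ricci flow against a solution of the conjugate heat equation. They bound this solution in $L^p$ and $W^{1,2}$ up to time zero by means of a space-time $L^2$-estimate for the curvature, which follows from a $W^{1,n}$-bound on the initial metric.

We have no such bound, and the space-time estimate has to come from the energy condition itself. We evolve $k$ by the heat equation along the Ricci flow. The key computation, Lemma~\ref{lma:evolution}, shows that $(\mu,J)$ then solves a heat equation whose source is a future causal vector, plus an infinitesimal boost, plus error terms. The error terms have no sign, so the maximum principle does not apply. We test instead against a solution of the adjoint system, which absorbs the boost. If the test vector is strictly timelike, the causal source controls the space-time $L^2$-norms of $\Rm$ and $\nabla k$, and these in turn control the errors.

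\subsection*{Organization of the paper}
In Section~\ref{sec:flow} we smooth the initial data and compute the evolution of the constraints. Section~\ref{sec:heat} contains the estimates for the backward heat system. Theorem~\ref{thm:main} is proved in Section~\ref{sec:preserve}, and Theorems~\ref{thm:vacuum} and~\ref{thm:maximal} in Section~\ref{sec:appl}.

\section{Smoothing initial data by Ricci flow: a priori estimates}\label{sec:flow}

We work on $\T^n=\mathbb R^n/\mathbb Z^n$ with its flat metric $\delta$ and coordinate derivatives $\partial$. The Ricci--DeTurck flow is
\begin{equation}\label{eqn:RDF}
\partial_tg=-2\Ric+\mathcal L_Wg,\qquad W^c=g^{ab}\Gamma^c_{ab}.
\end{equation}
In coordinates it reads $\partial_tg=g^{ab}\partial_a\partial_bg+O(|\partial g|^2)$. Pulling back by the flow of $-W$ turns it into the Ricci flow. We need the following result of Koch--Lamm \cite[Theorem 4.3]{KL}, applied to periodic data; see also \cite{Simon} and \cite[Lemma 2 and its proof]{Bamler}.

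\begin{thm}\label{thm:KL}
There are $\e_n>0$ and constants $C_m$ such that every smooth metric $g(0)$ on $\T^n$ with $|g(0)-\delta|\leq\e_n$ is the initial value of a smooth solution of \eqref{eqn:RDF} on $\T^n\times[0,1]$ satisfying
\[
|g(t)-\delta|\leq\tfrac1{10},\qquad|\partial^mg(t)|\leq C_mt^{-m/2}\quad(m\geq1).
\]
Two such solutions satisfy $\|g(t)-g'(t)\|_{L^\infty}\leq C_0\|g(0)-g'(0)\|_{L^\infty}$.
\end{thm}

Let $D_t$ be Uhlenbeck's time derivative in this gauge. It is the derivation on tensors that is given on $1$-forms by $D_tS_a=(\partial_tS-\mathcal L_WS)_a+R_{ab}S_b$ and commutes with contractions. It satisfies $D_tg=0$. With $\Delta$ the connection Laplacian, put
\[
\square=D_t-\Delta,\qquad\square^*=D_t+\Delta-R.
\]
Integrals are over $\T^n$ with respect to the volume form of $g(t)$, unless stated otherwise. For tensor fields $S,S'$ we have
\begin{equation}\label{eqn:dual}
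\frac d{dt}\int\la S,S'\ra=\int\la\square S,S'\ra+\la S,\square^*S'\ra.
\end{equation}
On functions, $\square=\partial_t-g^{ab}\partial_a\partial_b$. Recall that $\square R=2|\Ric|^2$ and $\square\Rm=\Rm*\Rm$.

Our convention is $[\nabla_a,\nabla_b]S_c=R_{abcd}S_d$ and $R_{ac}=R_{abcb}$. Let $\cR_{ab}$ denote the action of $[\nabla_a,\nabla_b]$ on the indices of a tensor $S$. The standard commutation formulas are
\begin{align*}
D_t\nabla_aS&=\nabla_aD_tS+R_{ab}\nabla_bS+(\nabla_b\cR_{ba})S,\\
\Delta\nabla_aS&=\nabla_a\Delta S+R_{ab}\nabla_bS+(\nabla_b\cR_{ba})S-2\cR_{ab}\nabla_bS.
\end{align*}
We write $\dv O(f)$ for the divergence of a tensor of norm at most $Cf$. Then
\begin{equation}\label{eqn:comm}
\begin{split}
\square\nabla_aS&=\nabla_a\square S+2\cR_{ab}\nabla_bS,\\
\square^*\nabla S&=\nabla\square^*S+\dv O(|\Rm||S|)+O(|\Rm||\nabla S|).
\end{split}
\end{equation}

Set $\gamma=1+|\partial g|$. The curvature and $\partial W$ are of the form $\dv O(\gamma)+O(\gamma^2)$. Hence, if $\phi$ is a time-independent tensor field and $|\phi|_1=|\phi|+|\partial\phi|$, then
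\begin{equation}\label{eqn:fixed}
\square\phi,\ \square^*\phi=\dv O(\gamma|\phi|_1)+O(\gamma^2|\phi|_1).
\end{equation}

Now let $k(t)$ be a symmetric $2$-tensor solving $\square k=0$, and let $H,\mu,J$ refer to $(g(t),k(t))$. Define
\[
F=|\Rm|+|\nabla k|,\qquad B_{abc}=\nabla_ak_{bc}-\nabla_bk_{ac}.
\]
An \emph{error term} is an expression of the form $\dv O(|k|F)+O(|k|^2F)$ with dimensional constants. We write $\simeq$ for equality up to error terms.

\begin{lma}\label{lma:evolution}
Let
\[
P=|\Ric|^2+\tfrac12|B|^2+|J|^2,\qquad\Pi_a=2R_{ab}J_b-2B_{abc}R_{bc}.
\]
Then $|\Pi|\leq P$, and
\begin{gather}
\square\mu\simeq P+2\la J,\nabla H\ra,\qquad\square J\simeq\Pi+2\mu\nabla H,\label{eqn:evo}\\
|\nabla k|^2\simeq\tfrac12|B|^2+|J+\nabla H|^2.\label{eqn:codazzi}
\end{gather}
\end{lma}

\begin{proof}
We have $\square H=0$. By \eqref{eqn:comm}, $\square\nabla H=0$ and
\begin{align*}
\square\mu&=|\Ric|^2+|\nabla k|^2-|\nabla H|^2,\\
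\square J_a&=2R_{bc}\nabla_bk_{ca}+2R_{dbac}\nabla_bk_{dc}.
\end{align*}
Write $K=\dv k=J+\nabla H$. Commuting derivatives gives $\nabla_ak_{bc}\nabla_bk_{ac}\simeq|K|^2$. Since $\frac12|B|^2=|\nabla k|^2-\nabla_ak_{bc}\nabla_bk_{ac}$, this proves \eqref{eqn:codazzi} and the formula for $\square\mu$.

The Bianchi identities $\nabla_bR_{bc}=\frac12\nabla_cR$ and $\nabla_bR_{dbac}=\nabla_cR_{da}-\nabla_aR_{dc}$, together with the product rule, give
\begin{gather*}
R_{bc}\nabla_bk_{ca}\simeq\tfrac12RK_a,\qquad R_{ab}\nabla_bH\simeq\tfrac12R\nabla_aH,\\
R_{dbac}\nabla_bk_{dc}\simeq R_{ad}K_d-R_{dc}\nabla_ak_{dc}.
\end{gather*}
Moreover,
\[
R_{dc}\nabla_ak_{dc}=B_{adc}R_{dc}+R_{dc}\nabla_dk_{ac}\simeq B_{adc}R_{dc}+\tfrac12RK_a.
\]
The terms $RK_a$ cancel in $\square J_a$, and we obtain $\square J\simeq\Pi+R\nabla H$. Finally, $(R-2\mu)\nabla H$ is an error term. This proves \eqref{eqn:evo}.

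To bound $\Pi$, take any orthonormal frame. Since $B_{11c}=0$,
\[
\Pi_1=2R_{11}J_1+2\sum_{b\geq2}R_{1b}(J_b-B_{1b1})-2\sum_{b,c\geq2}R_{bc}B_{1bc}.
\]
We estimate the three types of summands by
\[
R_{11}^2+J_1^2,\qquad2R_{1b}^2+J_b^2+B_{1b1}^2,\qquad R_{bc}^2+B_{1bc}^2,
\]
respectively. Thus $|\Pi_1|\leq|\Ric|^2+|J|^2+\sum_{b,c}B_{1bc}^2$. The last sum is at most $\frac12|B|^2$, because $B$ is antisymmetric in its first two indices.
\end{proof}

We now fix the setting for the rest of this section and the next two. Assume (i), (iii) and \eqref{eqn:hyp}. Hypothesis (ii) will be used only at the end of Section~\ref{sec:preserve}.

Fix $x_0\in M$ and coordinates centered at $x_0$ with $g_\infty(x_0)=\delta$. Choose $\rho<1/10$ so that $|g_\infty-\delta|<\e_n/2$ on the closed ball $\overline{B_{4\rho}}$, which we regard as a subset of $\T^n$. Take cutoff functions $\zeta_1\in C_c^\infty(B_{4\rho})$ and $\zeta_2\in C_c^\infty(B_{2\rho})$ with values in $[0,1]$, equal to $1$ on $B_{3\rho}$ and on $B_\rho$, respectively. For large $i$, let $(g(t),k(t))$ solve \eqref{eqn:RDF} and $\square k=0$ with
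\[
g(0)=\delta+\zeta_1(g_i-\delta),\qquad k(0)=\zeta_2k_i.
\]
The index $i$ is suppressed. Let $\bar g(t)$ be the flow starting from $\bar g=\delta+\zeta_1(g_\infty-\delta)$.

We consider the flow on $[0,T]$, always taking first $T$ small and then $i\geq i(T)$. The letter $C$ denotes constants independent of $T$ and $i$ in this range. We write $o(1)$ for a quantity with $\lim_{T\to0}\limsup_{i\to\infty}|o(1)|=0$, and $\iint$ for the integral over $\T^n\times[0,T]$.

By Theorem~\ref{thm:KL} and interpolation, $t^{m/2}|\partial^m(g(t)-\bar g(t))|\to0$ uniformly as $i\to\infty$, for every $m$. Since $\bar g(t)$ is smooth up to $t=0$,
\begin{equation}\label{eqn:eps}
\e:=\sqrt T+\sup_{\T^n\times[0,T]}\left(|g-\bar g|+\sqrt t\,|\partial g|+t|\partial^2g|\right)=o(1).
\end{equation}
In particular $t|\Rm|=o(1)$. For the same reason, $g(T)=\bar g+o(1)$ in $C^2$. The function $\eta=|g-\bar g|_\delta^2$ will serve as a barrier. The coordinate form of \eqref{eqn:RDF} gives
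\begin{equation}\label{eqn:eta}
\eta\leq\e^2,\qquad|\nabla\eta|\leq C\e\gamma,\qquad\square\eta\leq-\tfrac12\gamma^2+C.
\end{equation}

Although $k(0)$ is not assumed to be bounded, the energy condition bounds $k(t)$. We use a local maximum principle of the type found in \cite{Bamler,LT}.

\begin{lma}\label{lma:localMP}
Let $r\leq1/4$, and let $t_1$ be smaller than a dimensional constant. Suppose that $\varphi$ is smooth on $\T^n\times[0,t_1]$, with $\square\varphi\leq0$, $\varphi\leq1/t$, and $\varphi(\cdot,0)\leq0$ on $B_r(x)$. Then $\varphi(x,t)\leq r^{-12}t$.
\end{lma}

\begin{proof}
On $B_r(x)$ let $d(y)=r^2-|y-x|^2$ and $b=td^{-6}$. Then $\square b\geq d^{-6}(1-C_ntd^{-2})$. If $\varphi-b$ has a positive supremum, it is attained at a point with $d>0$ and $t>0$. There $b<1/t$, so $td^{-2}<t^{1/3}$ and $\square b>0$. This contradicts $\square(\varphi-b)\geq0$ at the maximum.
\end{proof}

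\begin{lma}\label{lma:k}
On $\T^n\times(0,T]$ we have $|H|\leq C$, $|\nabla H|\leq Ct^{-1/2}$ and $t|k|^2\leq C\e$.
\end{lma}

\begin{proof}
The first two bounds follow from (iii) and $\square(H^2+2t|\nabla H|^2)\leq0$.

By \eqref{eqn:hyp} and (iii), there is $C_1\geq0$ such that $\varphi=|k|^2-R-C_1$ is non-positive on $B_{3\rho}$ at $t=0$. Both $\varphi$ and $|k|^2$ are subsolutions of $\square$. Suppose that $t|k|^2\leq\frac12$ on $[0,t_1]\subset[0,T]$, which is true for small $t_1$. Then $\varphi\leq1/t$ on this interval. We apply Lemma~\ref{lma:localMP} with $r=\rho/2$, to $\varphi$ at points of $B_{5\rho/2}$ and to $|k|^2$ at all other points. This gives $|k|^2\leq|R|+C$ everywhere, so $t|k|^2\leq C\e<\frac12$ on $[0,t_1]$. By continuity we may take $t_1=T$.
\end{proof}

\section{A priori estimates for a backward heat system}\label{sec:heat}

Fix a smooth vector field $X$ on $\T^n$ with $\sup|X|_{\bar g}<\beta<1$. Let $U=(N,Z)$, a function and a vector field, be the solution on $[0,T]$ of
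\begin{equation}\label{eqn:adjoint}
\square^*N=-2\la\nabla H,Z\ra,\qquad\square^*Z=-2N\nabla H,\qquad U(T)=(1,X).
\end{equation}
This system is adjoint to the boost terms in \eqref{eqn:evo}. We measure $U$ by $|U|^2=N^2+|Z|^2$, and compare it with the positive solution $u$ of
\[
\square^*u=0,\qquad u(T)=1.
\]
By \eqref{eqn:dual}, $\int u$ is constant in time. We first show that $U$ stays uniformly timelike.

\begin{lma}\label{lma:cone}
We have $|N-u|\leq C\sqrt T\,u$ and $|Z|\leq(\beta+C\sqrt T)u$. In particular, $N$ is comparable to $u$, $|U|\leq2N$, and $N-|Z|\geq\frac12(1-\beta)N$.
\end{lma}

\begin{proof}
By Kato's inequality and Lemma~\ref{lma:k}, $\square^*|U|\geq-Ct^{-1/2}|U|$. Comparison with $2e^{2C(\sqrt T-\sqrt t)}u$, backwards in time, gives $|U|\leq Cu$. Hence $\square^*|N-u|$ and $\square^*|Z|$ are at least $-Ct^{-1/2}u$. We conclude by comparison with $2C(\sqrt T-\sqrt t)u$ and with $(\beta+2C(\sqrt T-\sqrt t))u$, respectively.
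\end{proof}

The function $u$ need not be uniformly bounded, but it satisfies integral bounds.

\begin{prop}\label{prop:Lp}
For $s\in\{2,-1\}$ we have $\sup_t\int u^s\leq C$ and $\iint\gamma^2u^s\leq C\e$. Consequently,
\[
\sup_t\int(N+N^{-1})\leq C,\qquad\iint\gamma^2(N+N^{-1})=o(1).
\]
\end{prop}

\begin{proof}
For both values of $s$ we have $\square^*u^s=2u^{s-2}|\nabla u|^2+(s-1)Ru^s$. Let $f=1-\eta/\e$. By \eqref{eqn:eta}, $\frac12\leq f\leq1$, $|\nabla f|\leq C\gamma$ and $\square f\geq(\frac12\gamma^2-C)/\e$. Since $R=\dv O(\gamma)+O(\gamma^2)$,
\[
\left|(s-1)\int fRu^s\right|\leq\int u^{s-2}|\nabla u|^2+C\int\gamma^2u^s.
\]
As $\e$ is small, \eqref{eqn:dual} yields
\[
\frac d{dt}\int fu^s\geq\frac1{4\e}\int\gamma^2u^s-\frac C\e\int fu^s.
\]
We integrate backwards from $T$ and use $T/\e\leq1$. This proves the first two bounds. The others follow from Lemma~\ref{lma:cone} and $u\leq u^2+u^{-1}$.
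\end{proof}

Fix $\chi\in C_c^\infty(B_\rho)$ with $0\leq\chi\leq1$. Constants may now depend on $\chi$. Put
\[
\psi=\chi^4,\qquad w=\psi N,\qquad Y=\frac{\nabla U}N,
\]
and
\[
\cQ=1+\iint F^2w+\int|k|^2w\,\Big|_{t=T}.
\]
This quantity is finite for each $i$, and we shall prove in Section~\ref{sec:preserve} that it is bounded. We write $o(\cQ)$ for $o(1)\cQ$. Integrals containing negative powers of $\chi$ are taken over $\{\chi>0\}$. Note that $\int\chi^{-4}w\leq C$.

The next result is the analogue of the $W^{1,2}$-estimate in \cite{LLS}. As there, it rests on an interpolation inequality of the type used in \cite{LS}.

\begin{prop}\label{prop:W12}
We have $\sup_t\int|Y|^2w+\iint|Y|^4w\leq C\cQ$.
\end{prop}

\begin{proof}
We integrate by parts in $\int|Y|^4w=\int\psi|Y|^2\la Y,\nabla U\ra$ and use $|U|\leq2N$. This bounds the integral by $C\int(|Y|^2|\nabla Y|+\chi^{-1}|Y|^3)w$. By Young's inequality,
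\begin{equation}\label{eqn:interp}
\int|Y|^4w\leq C\int|\nabla Y|^2w+C.
\end{equation}

A direct computation gives
\[
\square^*\frac{|\nabla U|^2}N=2N|\nabla Y|^2+2\la Y,\square^*\nabla U\ra-|Y|^2\square^*N.
\]
By \eqref{eqn:adjoint}, $|\square^*U|\leq CFN$. So \eqref{eqn:comm} shows that
\[
\square^*\nabla U=\dv O(FN)+O(F|Y|N).
\]
We apply \eqref{eqn:dual} with $S=\psi$, noting that $|\square\psi|\leq C\chi^2$, and integrate the divergence by parts:
\begin{align*}
\frac d{dt}\int|Y|^2w&\geq2\int|\nabla Y|^2w-C\int\chi^{-2}|Y|^2w\\
&\quad-C\int F\left(|\nabla Y|+|Y|^2+\chi^{-1}|Y|\right)w\\
&\geq\int|\nabla Y|^2w-C\int F^2w-C.
\end{align*}
The last step uses Young's inequality and \eqref{eqn:interp}. At time $T$ we have $|Y|=|\nabla X|\leq C$. Integrating in time and using \eqref{eqn:interp} once more completes the proof.
\end{proof}

We can now control the effect of the cutoff. Let $\omega=\chi^{-2}+(\gamma+|Y|)\chi^{-1}$. Then
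\begin{equation}\label{eqn:cutoff}
|\square^*(\psi U)-\psi\square^*U|\leq C\omega w,\qquad\iint\omega^2w=o(\cQ).
\end{equation}
Indeed, $\iint\chi^{-4}w\leq CT$, and $\iint\gamma^2\chi^{-2}w=o(1)$ by Proposition~\ref{prop:Lp}. Also $\iint|Y|^2\chi^{-2}w\leq C(T\cQ)^{1/2}$ by Proposition~\ref{prop:W12}. It follows from \eqref{eqn:dual} that every smooth function $f$ satisfies
\begin{equation}\label{eqn:weighted}
\left|\frac d{dt}\int fw-\int(\square f)w\right|\leq C\int|f|(F+\omega)w.
\end{equation}

\begin{prop}\label{prop:energy}
The following hold.
\begin{enumerate}
\item[(a)] $\iint|k|^4w=o(\cQ)$.
\item[(b)] The space-time integral of an error term against $w$, or against $\psi Z$, is $o(\cQ)$.
\item[(c)] $\iint F^2w\leq C\iint Pw+C+o(\cQ)$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) We have $\square(t|k|^4)\geq|k|^4-12t|k|^2|\nabla k|^2$. We integrate \eqref{eqn:weighted} with $f=t|k|^4$ and use $t|k|^2=o(1)$:
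\[
\iint|k|^4w\leq o(\cQ)+o(1)\iint|k|^2(F+\omega)w.
\]
Young's inequality and \eqref{eqn:cutoff} give (a).

(b) Since $|\nabla(\psi U)|\leq C(|Y|+\chi^{-1})w$, the integral is bounded by
\[
C\iint F|k|\left(|Y|+\chi^{-1}+|k|\right)w\leq C\cQ^{1/2}\left(\iint|k|^4w\right)^{1/4}\cQ^{1/4}.
\]
Here we used H\"older's inequality, Proposition~\ref{prop:W12} and (a). By (a), the right side is $o(\cQ)$.

(c) From $\frac d{dt}\int H^2u=-2\int|\nabla H|^2u$ we get $\iint|\nabla H|^2w\leq C$. Then \eqref{eqn:codazzi} and (b) give the required bound for $\iint|\nabla k|^2w$.

It remains to bound $\Rm$ in terms of $\Ric$. For $S=\Rm$ or $S=\Ric$ we have
\[
\square(t|S|^2)=|S|^2-2t|\nabla S|^2+o(1)|\Rm|^2.
\]
Moreover $t|S|^2\leq o(1)F$, and $|S|\leq C$ at time $T$. So \eqref{eqn:weighted} gives
\begin{equation}\label{eqn:LP}
\iint|S|^2w=2\iint t|\nabla S|^2w+o(\cQ).
\end{equation}
By the second Bianchi identity and commutation of derivatives,
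\[
|\nabla\Rm|^2=2|\dv\Rm|^2+\dv O(|\Rm||\nabla\Rm|)+O(|\Rm|^3),
\]
and $|\dv\Rm|\leq2|\nabla\Ric|$. We multiply by $tw$, integrate by parts and absorb the gradient term:
\[
\iint t|\nabla\Rm|^2w\leq C\iint t|\nabla\Ric|^2w+C\iint t|\Rm|^2\left(|\Rm|+|Y|^2+\chi^{-2}\right)w.
\]
The last integral is $o(\cQ)$, by $t|\Rm|=o(1)$ and Proposition~\ref{prop:W12}. With \eqref{eqn:LP}, we obtain $\iint|\Rm|^2w\leq C\iint|\Ric|^2w+o(\cQ)$.
\end{proof}

\section{Preservation of the dominant energy condition}\label{sec:preserve}

We test the constraints against the solution of \eqref{eqn:adjoint}, setting
\[
\cI(t)=\int\left(\mu N+J(Z)\right)\psi.
\]
The following almost monotonicity is the core of the argument.

\begin{thm}\label{thm:monotone}
We have $\cQ\leq C$ and $\cI(T)\geq\cI(0)-o(1)$.
\end{thm}

\begin{proof}
We differentiate $\cI$ using \eqref{eqn:dual}. The boost terms in \eqref{eqn:evo} cancel against the right sides of \eqref{eqn:adjoint}. By Proposition~\ref{prop:energy}(b), the error terms contribute $o(\cQ)$. By \eqref{eqn:cutoff} and Proposition~\ref{prop:energy}(a), the cutoff contributes at most
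\[
C\iint(F+|k|^2)\,\omega w=o(\cQ).
\]
Since $|\Pi|\leq P$, Lemma~\ref{lma:cone} gives
\begin{equation}\label{eqn:mono}
\begin{split}
\cI(T)-\cI(0)&=\iint\left(PN+\Pi(Z)\right)\psi+o(\cQ)\\
&\geq\frac{1-\beta}2\iint Pw-o(\cQ).
\end{split}
\end{equation}

On the support of $\psi$ we have $(g(0),k(0))=(g_i,k_i)$. By \eqref{eqn:hyp} and $|Z|\leq N$,
\begin{equation}\label{eqn:I0}
\cI(0)\geq\int\left(\mu_0N+J_0(Z)\right)\psi\,\Big|_{t=0}\geq-C.
\end{equation}
At time $T$, the functions $R$ and $H$ are bounded and $|\nabla(\psi X)|^2\leq C\psi$. Therefore
\begin{equation}\label{eqn:IT}
\cI(T)=\int\tfrac12\left(R+H^2-|k|^2\right)\psi-\la k-Hg,\nabla(\psi X)\ra\leq C-\frac14\int|k|^2\psi.
\end{equation}
Combining \eqref{eqn:mono}--\eqref{eqn:IT}, we find
\[
\iint Pw+\int|k|^2w\,\Big|_{t=T}\leq C+o(\cQ).
\]
Proposition~\ref{prop:energy}(c) now gives $\cQ\leq C+o(\cQ)$, and so $\cQ\leq C$. The second assertion follows from \eqref{eqn:mono}.
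\end{proof}

Next we show that $k$ and $U$ change little on $[0,T]$ in the weak sense.

\begin{lma}\label{lma:weak}
We have $\int\chi^2|k|\leq C$ at $t=0$. If $\phi$ is a fixed smooth time-independent tensor field of the appropriate type with $|\phi|_1\leq C\chi^2$, then
\[
\int\la k,\phi\ra\,\Big|_{t=0}^{t=T}=o(1),\qquad\int\la U,\phi\ra\,\Big|_{t=0}^{t=T}=o(1).
\]
\end{lma}

\begin{proof}
We know that $\cQ\leq C$. Applying \eqref{eqn:weighted} to $f=|k|^2$ and using Proposition~\ref{prop:energy}(a), we get $\sup_t\int|k|^2w\leq C$. The first assertion follows by the Cauchy--Schwarz inequality, since $\int N^{-1}\leq C$.

By \eqref{eqn:eta},
\[
\square(\eta|k|^2)\leq-\tfrac14\gamma^2|k|^2+C|k|^2+C|\nabla k|^2.
\]
So \eqref{eqn:weighted} with $f=\eta|k|^2$ gives $\iint\gamma^2|k|^2w\leq C$. By \eqref{eqn:dual} and \eqref{eqn:fixed}, the change of $\int\la k,\phi\ra$ is at most
\[
C\iint(|\nabla k|+\gamma|k|)\gamma\chi^2\leq C\left(\iint(|\nabla k|^2+\gamma^2|k|^2)w\right)^{1/2}\left(\iint\frac{\gamma^2}N\right)^{1/2}.
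\]
This is $o(1)$ by Proposition~\ref{prop:Lp}. Similarly, the change of $\int\la U,\phi\ra$ is at most
\[
C\iint\left(\gamma|Y|+\gamma^2+t^{-1/2}\right)\chi^2N,
\]
which is $o(1)$ by Propositions~\ref{prop:Lp} and~\ref{prop:W12}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lma:k}, there is a fixed $T_0>0$ such that $t|k|^2\leq1$ on $(0,T_0]$ for all large $i$. By interior parabolic estimates, a subsequence of $k(t)$ converges smoothly on $\T^n\times(0,T_0]$. The limit $\hat k(t)$ solves $\square\hat k=0$ along $\bar g(t)$. We pass to this subsequence.

We claim that $\hat k(t)\to k_\infty$ in $C^\infty_{\loc}(B_\rho)$ as $t\to0$. Since $\chi$ is arbitrary, the bound $\cQ\leq C$ shows that $\hat k(t)$ stays bounded in $L^2_{\loc}(B_\rho)$ as $t\to0$. By Lemma~\ref{lma:weak}, $k_i$ is bounded in $L^1_{\loc}(B_\rho)$. Together with (i) and (ii), this gives
\[
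\int\la k_i,\phi\ra_{g_i}\,d\mathrm{vol}_{g_i}\to\int\la k_\infty,\phi\ra_{g_\infty}\,d\mathrm{vol}_{g_\infty}
\]
for every smooth $\phi$ with compact support in $B_\rho$. Using Lemma~\ref{lma:weak} again, we see that $\hat k(t)\to k_\infty$ weakly on $B_\rho$.

Let $k'(t)$ be the smooth solution of $\square k'=0$ along $\bar g(t)$ with $k'(0)=\zeta_2k_\infty$. The coefficients of this parabolic system are smooth up to $t=0$, and we extend them smoothly to small negative times. The difference $\hat k-k'$, extended by zero for $t<0$, is then a distributional solution over $B_\rho$. By interior regularity it is smooth. This proves the claim.

It follows that
\[
\cI(T)=\int\left(\mu_\infty+J_\infty(X)\right)\psi\,d\mathrm{vol}_{g_\infty}+o(1).
\]
For the other endpoint we apply Lemma~\ref{lma:weak} to $U$. We approximate $(\mu_0,J_0)$ uniformly by smooth fields, which is allowed because $\int|U|\leq C$. Then \eqref{eqn:I0} gives
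\[
\cI(0)\geq\int\left(\mu_0+J_0(X)\right)\psi\,d\mathrm{vol}_{g_\infty}-o(1).
\]
By Theorem~\ref{thm:monotone},
\[
\int\left(\mu_\infty-\mu_0+(J_\infty-J_0)(X)\right)\chi^4\,d\mathrm{vol}_{g_\infty}\geq0.
\]
This holds for all $\chi$ and all $X$ with $\sup|X|_{\bar g}<1$. Hence $\mu_\infty-\mu_0\geq|J_\infty-J_0|_{g_\infty}$ at $x_0$.
\end{proof}

\section{Limits of vacuum data and of maximal foliations}\label{sec:appl}

We start with vacuum data. We add a high-frequency gravitational wave that cancels $(\mu,J)$ on average, in the manner of \cite{CB,Touati}, and then remove the remaining error by a conformal correction.

\begin{proof}[Proof of Theorem~\ref{thm:vacuum}]
The ``if'' part is Theorem~\ref{thm:main}. For the converse, write $(g,k)=(g_\infty,k_\infty)$ and assume $\mu\geq|J|$. We work in a coordinate ball $B_{r_0}$ centered at the given point, with $g(0)=\delta$. Let $p=2n$.

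\emph{Step 1.} We construct smooth $(g_i',k_i')$ on $B_{r_0}$ such that
\begin{equation}\label{eqn:approx}
\begin{gathered}
|\partial g_i'|+|k_i'|\leq C,\qquad g_i'\to g\ \text{uniformly},\qquad k_i'\to k\ \text{weakly},\\
(\mu_i',J_i')\to0\quad\text{in }W^{-1,p}(B_{r_0}).
\end{gathered}
\end{equation}
Consider a small ball with center $y$ and a cutoff $\theta$ supported in it, with $0\leq\theta\leq1$. Choose a constant covector $\xi$ with $|\xi|_{g(y)}=1$ and $J(y)=|J(y)|\xi$. Since $\mu\geq|J|$, there are $a,b\geq0$ with
\[
a^2+b^2=4\mu(y),\qquad ab=2|J(y)|.
\]
Since $n\geq3$, there is a smooth symmetric tensor $E$ on the ball with $|E|_g=1$, $\tr_gE=0$ and $E(\xi^\sharp,\cdot)=0$. Set
\[
g'=g+2a\lambda\theta\sin(\xi\cdot x/\lambda)E,\qquad k'=k+b\theta\cos(\xi\cdot x/\lambda)E.
\]
The terms of order $\lambda^{-1}$ in $(\mu',J')$ vanish by the choice of $E$, so $(\mu',J')$ stays bounded as $\lambda\to0$. The terms that are linear in the perturbation tend weakly to zero.

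Up to $O(\lambda)$, the quadratic terms can be computed with $g$, $\theta$ and $E$ frozen. For a metric $ds^2+\sigma(s)$ with flat level sets and a tensor $k(s)$ tangent to them, put $A=\frac12\sigma^{-1}\partial_s\sigma$. Then
\[
R=-2\partial_s\tr A-(\tr A)^2-|A|^2,\qquad J=-\left(\la A,k\ra+\partial_sH\right)ds.
\]
In our case $A=a\theta|\xi|_g\cos(\xi\cdot x/\lambda)E+O(\lambda)$. Averaging over a period gives
\[
\mu'\rightharpoonup\mu-\tfrac14\theta^2\left(a^2|\xi|_g^2+b^2\right),\qquad J'\rightharpoonup J-\tfrac12ab\,\theta^2\xi.
\]
The convergence is weak-$*$ in $L^\infty$, hence strong in $W^{-1,p}$.

We now do this simultaneously in finitely many disjoint small balls, with cutoffs equal to $1$ on most of $B_{r_0}$. The weak limit is then as small as we wish in $L^p$. The amplitudes $a,b$ are uniformly bounded, so a diagonal sequence satisfies \eqref{eqn:approx}.

\emph{Step 2.} We drop the index $i$. For a function $f$ and a $1$-form $V$, let $LV$ be the $g'$-trace-free part of $\partial_aV_b+\partial_bV_a$, and put
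\[
m=k'+LV,\qquad g''=e^{2f}g',\qquad k''=e^{2f}m.
\]
Then $H''=H'$. With all operations taken with respect to $g'$,
\begin{align*}
e^{2f}\mu''&=\mu'-(n-1)\Delta f-\tfrac{(n-1)(n-2)}2|\nabla f|^2\\
&\quad+\tfrac12e^{2f}\left(H'^2-|m|^2\right)-\tfrac12\left(H'^2-|k'|^2\right),\\
J''&=J'+\dv LV+n\,m(\nabla f,\cdot)-H'df.
\end{align*}
We solve $(\mu'',J'')=0$ for $v=(f,V)\in W^{1,p}_0(B_r)$, normed by $\|\partial v\|_{L^p}$.

The Euclidean operator
\[
v\mapsto\left(-(n-1)\Delta f,\ \Delta V+(1-\tfrac2n)\,d\dv V\right)
\]
consists of a Laplacian and a Lam\'e operator. By the standard $L^p$-theory, it is an isomorphism $W^{1,p}_0(B_r)\to W^{-1,p}(B_r)$. By scaling, the norm of its inverse does not depend on $r$. By \eqref{eqn:approx} and Poincar\'e's inequality, the remaining linear terms have operator norm at most $Cr$ for large $i$. We fix $r$ so small that they can be absorbed.

The nonlinear terms are smooth in $f$ and at most quadratic in $\partial v$, with coefficients bounded independently of $i$. We have $W^{1,p}_0\subset L^\infty$ and $L^{p/2}\subset W^{-1,p}$. So on the ball of small radius $\varrho$ in $W^{1,p}_0(B_r)$, these terms have Lipschitz constant at most $C_r\varrho$.

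For large $i$, the contraction principle therefore gives a solution $v_i$, and $v_i\to0$ in $W^{1,p}$. Interior elliptic regularity shows first that $v_i\in W^{2,n}_{\loc}$, and then that $v_i$ is smooth. The vacuum data $(g_i'',k_i'')$ satisfy (i)--(iii) on $B_r$.
\end{proof}

For maximal slices, the expression \eqref{eqn:IT} is concave in $k$. This allows us to average over the slices.

\begin{proof}[Proof of Theorem~\ref{thm:maximal}]
The second fundamental forms of the slices are $k_i=\partial_\tau g_i/(2\alpha_i)$, with $\alpha_i>0$. By maximality, $\det g_i$ does not depend on $\tau$. The same is then true of $\det g_\infty$, so $H_\infty=0$.

Fix $(\tau_0,x_0)$. We choose the coordinates and the radius $\rho$ of Section~\ref{sec:flow} so that $|g_\infty(\tau)-\delta|<\e_n/2$ on $\overline{B_{4\rho}}$ for all $\tau$ in a small compact interval $I'$ around $\tau_0$. We also fix $\chi$ and a field $X$ that is admissible for all $\tau\in I'$. Recall that Theorem~\ref{thm:monotone} and Lemma~\ref{lma:weak} do not use (ii).

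We apply Lemma~\ref{lma:weak} to the sequences $(g_i(\tau_i),k_i(\tau_i))$ with $\tau_i$ convergent in $I'$. This shows that $\int\chi^2|k_i(\tau)|$ is bounded uniformly in $i$ and $\tau\in I'$. As $\chi$ is arbitrary,
\[
k_i-\frac{\partial_\tau g_i}{2\alpha_\infty}=\left(1-\frac{\alpha_i}{\alpha_\infty}\right)k_i\to0\quad\text{in }L^1_{\loc}(I'\times B_\rho).
\]
Hence $k_i\to k_\infty$ as distributions in $(\tau,x)$.

Now fix $\tau\in I'$ and let $\phi=\psi k_\infty+\nabla^{g_\infty}(\psi X)$, so that $|\phi|_1\leq C\chi^2$. Along the flow of Section~\ref{sec:flow} we have $H\equiv0$. We insert $-|k|^2\leq|k_\infty|^2-2\la k,k_\infty\ra$ into the identity in \eqref{eqn:IT}. Since $\cQ\leq C$ and $g(T)=\bar g+o(1)$ in $C^2$, we obtain
\[
\cI(T)\leq\frac12\int\left(R_\infty+|k_\infty|^2\right)\psi\,d\mathrm{vol}_{g_\infty}-\int\la k,\phi\ra\,\Big|_{t=T}+o(1).
\]
Here $\cI(0)\geq0$. Thus Theorem~\ref{thm:monotone} and Lemma~\ref{lma:weak} give
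\[
\limsup_{i\to\infty}\int\la k_i(\tau),\phi\ra\leq\frac12\int\left(R_\infty+|k_\infty|^2\right)\psi,
\]
where products and volume now refer to $g_\infty(\tau)$.

We multiply by a non-negative $\theta\in C_c^\infty(\operatorname{int}I')$ and integrate in $\tau$. The uniform $L^1$-bound justifies Fatou's lemma, and we may replace $k_i$ by $k_\infty$ on the left. After an integration by parts, the inequality becomes
\[
\int_{I'}\theta\int\left(\mu_\infty+J_\infty(X)\right)\psi\,d\tau\geq0.
\]
Since $\theta$, $\chi$ and $X$ are arbitrary, $\mu_\infty\geq|J_\infty|$ at $(\tau_0,x_0)$.
\end{proof}

\end{document}
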